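\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{MT}[1]{\bigskip\noindent{\bf #1}\ \begin{em}}{\end{em}\bigskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\C}{\mathbb C}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}
\newcommand{\hT}{\widehat T}
\newcommand{\hY}{\widehat Y}
\newcommand{\hL}{\widehat L}

\begin{document}

\begin{center}
{\Large\bf Parameter Scaling and Limit Models for the Mandelbrot Set}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We compare the Mandelbrot set near a parameter $c$ with the filled Julia set of $z\mapsto z^2+c$ near the critical value. At every recurrent Yoccoz parameter, the principal parapuzzle pieces that follow non-central returns are asymptotically linear images of the dynamical pieces, and the corresponding moduli differ by $o(1)$. We then prove that the two sets have exactly the same blow-ups at $c$. This holds for all real $c$ in the Mandelbrot set, and for all complex $c$ except possibly those with an irrationally indifferent cycle and infinitely renormalizable ones without a priori bounds. At infinitely renormalizable parameters with a priori bounds, of arbitrary combinatorial type, both sets are hairy.
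\end{abstract}

The Mandelbrot set $M$ near a parameter $c$ is expected to resemble the filled Julia set $K_c$ of $f_c(z)=z^2+c$ near the critical value $c$. Tan Lei \cite{T} proved this when the critical point is preperiodic, and Rivera-Letelier \cite{RL} when it is non-recurrent and lies in the Julia set.

Wenstrom \cite{W} treated a recurrent case, the real Fibonacci parameter. He showed that the principal parapuzzle pieces $P^n$ converge in shape to the filled Julia set of $z^2-1$, and that $\md(P^{n-1},P^n)/n\to\frac23\ln2$. Here $\md(A,B)$ is the modulus of $A\setminus\ov B$, a round annulus having modulus $\ln(R/r)$. P\'erez \cite{P} extended these results to his $Q$-recurrent parameters. Graczyk and \'Swi\c atek \cite{GS1,GS2} proved asymptotically conformal similarity at almost every point of $\partial M$ for harmonic measure. In the infinitely renormalizable case Milnor \cite{Mi} conjectured that magnifications of $M$ fill the plane. Lyubich \cite{L3} proved this for real parameters of bounded type, after McMullen \cite{McM2} had done so for their Julia sets.

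We remove the combinatorial restrictions from these statements. Call $c\in M$ a {\it Yoccoz parameter} if $f_c$ is at most finitely renormalizable and all its cycles are repelling. If its critical point is recurrent, let $V^0\supset V^1\supset\cdots$ be the principal nest, $g_n:V^n\to V^{n-1}$ the return maps, and $P^n$ the parapuzzle piece corresponding to $f_c(V^n)$. Call the level $n$ {\it free} if the preceding return is non-central, that is, $g_{n-1}(0)\notin V^{n-1}$. There are always infinitely many free levels.

\begin{MT}{Theorem A: (Parapuzzle scaling and geometry)}
Let $c$ be a Yoccoz parameter with recurrent critical point. As $n\to\infty$ through the free levels, the following hold.
\begin{enumerate}
\item There are numbers $\tau_n\neq0$ and homeomorphisms $\eta_n:\ov{P^n}\to\ov{f_c(V^n)}$ such that, uniformly on $\ov{P^n}$,
\[ \eta_n(\la)-c=\tau_n(\la-c)(1+o(1)). \]
\item $\md(P^n,P^{n+1})=2\md(V^n,V^{n+1})+o(1)$.
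\end{enumerate}
If the gaps between free levels are bounded, both statements hold through all levels. In that case $\tau_n=\tau$ may be taken independent of $n$, and the error in part 1 is exponentially small.
\end{MT}

For the Fibonacci parameter this sharpens both parts of Wenstrom's theorem. A single linear map carries the dynamical pieces asymptotically to the parameter pieces, and
\begin{equation}\label{fib}
\md(P^n,P^{n+1})=\tfrac23\,n\ln2+\text{const}+o(1).
\end{equation}

The next theorem concerns the sets themselves, at all scales. A {\it limit model} of a closed set $A$ at $x\in A$ is a limit, in the Hausdorff topology on compact sets, of $(A-x)/\sigma_\nu$ for some nonzero complex numbers $\sigma_\nu\to0$. We call $A$ {\it hairy} at $x$ if its only limit model is $\C$. An infinitely renormalizable map has {\it a priori bounds} if infinitely many of its (simple) renormalizations have modulus at least some $m>0$.

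\begin{MT}{Theorem B: (Equality of limit models)}
Let $c\in M$. Suppose that $f_c$ has no irrationally indifferent cycle, and that it has a priori bounds if it is infinitely renormalizable. Then $M$ and $K_c$ have the same limit models at $c$. In particular this holds for every $c\in[-2,1/4]$.

In the bounded gap case of Theorem A, the sets $(K_c-c)/r$ and $\tau(M-c)/r$ have the same limits along every sequence $r\to0$.
\end{MT}

\begin{MT}{Theorem C: (Hairiness)}
If $f_c$ is infinitely renormalizable with a priori bounds, then both $M$ and $K_c$ are hairy at $c$. In particular $M$ is hairy at every real infinitely renormalizable parameter.
\end{MT}

\noindent{\bf Remark.} The statement one would like is Theorem B for every $c\in M$. We do not prove it in the two excluded cases. When the gaps between free levels are unbounded, our similarity factor depends on the scale, and we do not claim that it converges.

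\medskip

The main outside input is Lyubich's theorem on the growth of the principal moduli \cite{L1}. Transferring it to the parameter plane by holomorphic motions is the method of \cite{L2}. Almost conformal phase-parameter maps on individual parapuzzle pieces appear in \cite{AM} and \cite{GS1}; the note in \cite{GS1} also announces a quadratic result that goes beyond harmonic measure. Part 1 of Theorem A is a refinement of those constructions. Our additions are the matching of the factors at successive levels and the control of every intermediate scale, including the scales inside long central cascades. Lemma \ref{deep} adapts \cite[Lemma 2.2]{ALS}, and the dense layers of Lemma \ref{layer} are the ``hedgehog layers'' discussed in \cite{GS2}.

Sections 1 and 2 review holomorphic motions and the puzzle. Section 3 introduces the parameter map, Section 4 uses it to compare the two planes at one scale, and Section 5 deals with long cascades. Theorems A and B are proved in Section 6 and Theorem C in Section 7. The distortion estimates (G1)--(G4) are collected in the Appendix.

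\section{Background Material}

The parameter $c$ is fixed, $\la$ is a variable parameter, and $f=f_c$, $K=K_c$. Constants $C$ and those implied by $O(\cdot)$ and $\asymp$ are absolute unless stated otherwise. Two sets are {\it $\eps$-close in $D(0,R)$} if every point of either set in that disc is within $\eps$ of the other set.

We write $\Phi_\la$ for the B\"ottcher coordinate of $f_\la$, continued along unbroken external rays. By \cite{DH1}, $\Phi_M(\la)=\Phi_\la(\la)$ maps $\C\setminus M$ conformally onto the exterior of the unit disc.

All holomorphic motions have base point $c$. We use three standard facts about them (see \cite{Sl}, \cite{DH2} and \cite[\S2]{L2}).
\begin{itemize}
\item[(H1)] A motion over a Jordan disc extends to a motion $h_\la$ of the plane. If it is defined over $D(c,w)$, the dilatation of $h_\la$ is at most $(w+|\la-c|)/(w-|\la-c|)$.
\item[(H2)] If $F$ is holomorphic, $\eta(\la)=h_\la^{-1}(F(\la))$ is constant or locally quasiregular, with dilatation at $\la$ at most that of $h_\la$. Its local degree at $\la_0$ is the order of vanishing of $F(\la)-h_\la(\eta(\la_0))$.
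\item[(H3)] If $H_t$ is a motion over $|t|<1$, based at $t=0$ and fixing $0$ and $1$, then
\[ |\log(H_t(\zeta)/\zeta)|\le C|t|\,(1+|\ln|\zeta||)\qquad(|t|\le1/2). \]
In particular $H_t(\zeta)=\zeta+O(|t|)$ for bounded $\zeta$. This is the Schwarz lemma for maps into $\C\setminus\{0,1\}$.
\end{itemize}

\begin{lemma}[Near linearity]\label{lin}
Let $h_\la$ be a motion of the plane over $D(c,w)$ and let $F$ be holomorphic there. Suppose that $\eta(\la)=h_\la^{-1}(F(\la))$ is injective, and put $y=F(c)$. Then there is $\tau\ne0$ such that
\[ \eta(\la)-y=\tau(\la-c)\bigl(1+O(|t|^{1/2})\bigr),\qquad t=(\la-c)/w,\quad |t|\le t_0, \]
where $t_0>0$ is a small absolute constant. In particular the image of $\eta$ contains $D(y,|\tau|w/C)$.
\end{lemma}

\begin{proof}
Put $b=\eta(c+w/2)$ and
\[ \psi(t)=\frac{F(\la)-h_\la(y)}{h_\la(b)-h_\la(y)},\qquad \zeta(t)=\frac{\eta(\la)-y}{b-y}. \]
The holomorphic function $\psi$ vanishes only at $0$, where it has a simple zero, and equals $1$ only at $1/2$.

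Such functions form a compact family. Indeed, they are normal off $\{0,1/2\}$ by Montel's theorem. The limit $\infty$ is excluded by the maximum principle applied to $t/\psi(t)$. A finite limit extends to the disc and is non-constant, and its zero is simple by Hurwitz's theorem. Hence $|\psi'(0)|\asymp1$ and $\psi(t)=\psi'(0)t(1+O(t))$.

Now $\psi(t)=H_t(\zeta(t))$ for a motion as in (H3). Therefore $|\log(\psi/\zeta)|\le C|t|\ln(1/|t|)$ for small $t$. Take $\tau=(b-y)\psi'(0)/w$.
\end{proof}

\section{Puzzles, Parapuzzles and Margins}

In Sections 2--5, $c$ is a Yoccoz parameter with recurrent critical point. For the standard facts in this section see \cite{H,Ro,L2,ALS}.

\head{The puzzle}
Let $\alpha$ be the dividing fixed point of the last renormalization of $f$, or of $f$ itself if it is not renormalizable. The rays landing on the orbit of $\alpha$ and one equipotential bound the puzzle pieces of depth $0$. Their pullbacks under $f^j$ are the pieces of depth $j$. We take pieces to be open. Two pieces are nested or disjoint, and the orbit of the boundary of a piece never enters that piece.

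By Yoccoz's theorem the {\it critical} pieces, those containing $0$, shrink to $0$. One of them, $V^0$, has a boundary that never returns to $\ov{V^0}$. The principal nest is defined by letting $V^n$ be the pullback of $V^{n-1}$ along the first return of $0$. The nests of \cite{L1} and \cite{W} have this form once finitely many levels are discarded.

\head{The parapuzzle}
Let $T$ be a critical piece of large depth and $Y=f(T)$. The parapuzzle piece $P(T)\ni c$ is the Jordan disc bounded by the parameter rays and equipotentials that correspond to $\partial Y$. Thus $P^n=P(V^n)$. These discs are nested and, by Yoccoz's theorem, shrink to $c$.

The curve $\partial Y$ moves holomorphically over a neighborhood of $\ov{P(T)}$, preserving B\"ottcher coordinates, and bounds a piece $Y(\la)$. We have $\la\in Y(\la)$ on $P(T)$ and $\la\in\partial Y(\la)$ on $\partial P(T)$. Over $P(T)$ all pieces of depth at most that of $T$ persist with the same combinatorics. We put
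\[ \delta(T)=\dist(c,\partial P(T)),\qquad d(T)=\dist(c,\partial Y). \]

\head{Landing domains}
Let $E=E(T)$ be the set of points whose orbits never enter $T$. The components of $\C\setminus E$ are the {\it landing domains}. Each is a piece mapped univalently onto $T$ by its first landing iterate, and $T$ is one of them. The preimages of the landing domains in $Y$ are the {\it return domains} in $T$.

The return domain containing $0$ is the {\it first child} $T'$. More generally, a critical piece $\hT\subsetneq T$ is a {\it child} of $T$ if some iterate maps $f(\hT)$ univalently onto $T$. Every critical pullback of $T$ other than $T$ lies in $T'$.

Escaping points are dense in $E$, and $E$ contains the ray from each of them to infinity. For $\la\in P(T)$ the critical value stays in $Y(\la)$, so the B\"ottcher motion can be pulled back along orbits in $E$. This gives a holomorphic motion of $E$ over $P(T)$. It commutes with the dynamics, preserves the B\"ottcher coordinates of escaping points, and takes $E\cap K$ into $K_\la$.

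We fix an extension $h_\la$ of this motion to the plane. It takes each landing domain $L$ to a landing domain $L(\la)$ of $T(\la)$ with the same landing time. If $\hT\subset T$, the motions for $T$ and $\hT$ agree on $E(T)\subset E(\hT)$.

\head{Lyubich's theorem}
Let $n_1<n_2<\cdots$ be the free levels.

\begin{theorem}[Lyubich]\label{lyu}
There is $\beta=\beta(c)>0$ such that, for all large $l$ and all $\la\in P^{n_l}$,
\[ \md\bigl(V^{n_l-1}(\la),V^{n_l}(\la)\bigr)\ge\beta l. \]
\end{theorem}

This is \cite[Theorem III]{L1}, in the form for general return maps stated in \cite[Theorem 4.2]{AM}. The constant depends only on a lower bound for $\md(V^0,V^1)$, and the estimate at a given level involves only the return maps up to that level. This gives the uniformity in $\la$, as in \cite{L2}.

\head{Margins}
Define the {\it margin} $m(T)$ as the infimum of $\md(Y(\la),L(\la))$ over all $\la\in P(T)$ and all landing domains $L\subset Y$. By (G2), every return domain has modulus at least $m(T)/2$ in $T(\la)$.

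\begin{lemma}\label{margin}
We have $m(V^{n_l})\ge\beta l$ for large $l$. If $\hT$ is a child of $T$, then $m(\hT)\ge m(T)/2$.
\end{lemma}

\begin{proof}
We argue for a fixed $\la$ and suppress it. Let $\hT$ be a child of $T$, and let $f^j:f(\hT)\to T$ be univalent. The earlier images of $f(\hT)$ do not contain $0$ and have smaller depth than $\hT$, so they miss $\hT$. Hence $f^j$ takes a landing domain of $\hT$ in $f(\hT)$ to a landing domain $L$ of $\hT$ in $T$. We must bound $\md(T,L)$ from below.

Either $L=\hT\subset T'$, or all points of $L$ return to $T$. In both cases $L$ lies in a return domain. This proves the second claim.

For the first, let $T=V^{n_l-1}$ and $\hT=T'$. Pull $T$ back along the orbit of $L$ until it lands on $T'$. This gives a piece $L^+$ with $L\subset L^+\subset T$. If an intermediate pullback contained $0$, it would lie in $T'$, and $L$ would have landed earlier. So the pullback is univalent and $\md(T,L)\ge\md(L^+,L)=\md(T,T')\ge\beta l$.
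\end{proof}

\section{The Parameter Map}

Let $m(T)\ge1$. The {\it parameter map} of $T$ is
\[ \eta_T:P(T)\to Y,\qquad \eta_T(\la)=h_\la^{-1}(\la). \]
We begin with two observations.

(i) {\it If $a\in E$ escapes, then $\la-h_\la(a)$ has at most one zero in $P(T)$, and it is simple.} Indeed, at a zero we have $\Phi_M(\la)=\Phi_c(a)$. Near it $\Phi_M(\la)-\Phi_c(a)=\Phi_\la(\la)-\Phi_\la(h_\la(a))$, and $\Phi_M$ is univalent.

(ii) {\it Let $L$ be a piece with $\partial L\subset E$ and $\md(Y(\la),h_\la L)\ge1$ on $P(T)$. Then $\dist(h_\la L,\partial Y(\la))$ is bounded below on $P(T)$.} Indeed, a fixed iterate maps an arc of $\partial(h_\la L)$ onto a whole equipotential. So $\diam h_\la L$ is bounded below, and (G1) applies. Since $\dist(\la,\partial Y(\la))\to0$ as $\la\to\partial P(T)$, the set $\{\la:\la\in h_\la\ov L\}$ is compact in $P(T)$.

\begin{lemma}[Injectivity of the parameter map]\label{inj}
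The map $\eta_T$ is injective.
\end{lemma}

\begin{proof}
For $z\in Y$ let $\nu(z)$ count the zeros of $\la-h_\la(z)$ with multiplicity. The condition $\nu(z)\ge2$ is open by Rouch\'e's theorem. So (i) and the density of escaping points give $\nu\le1$ on $E\cap Y$. If $z$ ranges over the closure of a landing domain, the zeros stay in a compact set by (ii). Thus $\nu$ is constant there, and it is at most $1$ on the boundary.
\end{proof}

Let $\tau(T)$ be the factor given by Lemma \ref{lin} for $\eta_T$ on $D(c,\delta(T))$.

\begin{lemma}\label{deep}
Let $\hT\subset T$ be a critical piece and $\hY=f(\hT)$. Suppose that $\partial\hY\subset E$ and that $\md(Y(\la),h_\la\hY)\ge\mu$ on $P(T)$, with $\mu$ large. Then
\[ P(\hT)\subset D\bigl(c,Ce^{-\mu}\delta(T)\bigr), \]
and $\eta_T$ maps $\ov{P(\hT)}$ homeomorphically onto the closure of $\hY$.
\end{lemma}

\begin{proof}
By (ii), $\ov{P(\hT)}\subset P(T)$. The injective map $\eta_T$ sends $P(\hT)$ into $\hY$ and boundary into boundary. This gives the last claim.

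Let $a\in\partial\hY$ escape, and choose $b\in\partial\hY$ with $|b-a|\ge|c-a|$. Put
\[ \psi(\la)=\frac{\la-h_\la(a)}{h_\la(b)-h_\la(a)}. \]
By (ii) and (G1), $|\psi|>R$ near $\partial P(T)$, where $R=e^\mu/C$. So $\psi$ is proper over $D(0,R)$. Its degree is one, by (i) and because $|\psi(c)|\le1$.

Let $\varphi:D(0,R)\to P(T)$ be the inverse. Koebe's theorem gives $|\varphi(0)-c|\le C|\varphi'(0)|$ and $\delta(T)\ge R|\varphi'(0)|/C$. The points $\varphi(0)=\eta_T^{-1}(a)$ are dense in $\partial P(\hT)$, and the inclusion follows.
\end{proof}

\section{Comparing the Two Planes at One Scale}

Inside long cascades we shall have to follow the critical value for many iterates before making a comparison. The following definition allows for this.

A {\it frame} is a triple $(T,q,w)$, with $m(T)\ge1$, $q\ge0$ and $0<w\le\delta(T)$, such that
\[ \eta(\la)=h_\la^{-1}(F(\la)),\qquad F(\la)=f_\la^q(\la), \]
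is injective on $D(c,w)$. We write $y=f^q(c)$, and $\tau$ for the factor of Lemma \ref{lin}. The {\it basic frame} of $T$ is $(T,0,\delta(T))$.

\begin{proposition}\label{match}
Let $R\ge1$, and let $\eps$ be small in terms of $R$. Suppose that a frame and a number $\rho>0$ satisfy
\[ e^{-m(T)}\le\eps,\qquad \dist(y,E)\le\rho\le\eps|\tau|w. \]
Then $(K-y)/\rho$ and $\tau(M-c)/\rho$ are $O(\eps^{1/4})$-close in $D(0,R)$. The constant depends only on $R$.
\end{proposition}

\begin{proof}
Put $\sigma=\rho/\tau$ and $W=D(c,\eps^{-1/2}|\sigma|)\subset D(c,\eps^{1/2}w)$. The set $E$ may have large gaps at scale $\rho$, so we first extend its motion into them.

{\it Refining the motion.} By Lemma \ref{lin} applied to $\eta_T$, the set $\eta_T(W)$ lies in the open hyperbolic disc $\Delta$ of $Y$ with center $c$ and radius $C\eps^{1/2}$. Hence $h_\la(x)\ne\la$ for $x\in Y\setminus\Delta$ and $\la\in W$.

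For each landing domain $L$, let $G:L\to Y$ be the landing map followed by $f$. It has degree two and critical value $c$. Let $Z$ be the union of $E$ and of all the sets $G^{-1}(E\cap Y\setminus\Delta)$. The motion of $E\cap Y\setminus\Delta$ avoids the critical value over $W$, so it lifts by each $G$. We obtain a motion $h'_\la$ of $Z$ over $W$ which equals $h_\la$ on $E$, and
\[ h'_\la(z)\in K_\la\iff z\in K. \]

Call the components of the open set $\C\setminus Z$ {\it islands}. An island is a component of $G^{-1}(X)$, where $X$ is either a landing domain in $Y$, or the union of $\Delta$ with the landing domains that meet it. In both cases $X$ meets $K$ and has hyperbolic diameter $O(\eps^{1/2})$ in $Y$.

It follows that every island meets $K$. Since $K$ is connected, so does the boundary of the island, and this boundary lies in $Z$. By (G2) an island has hyperbolic diameter $O(\eps^{1/4})$ in its landing domain. By (G1), the island through $x$ has Euclidean diameter $O(\eps^{1/4})\dist(x,E)$. Thus
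\begin{equation}\label{isl}
\text{every island meeting $D(y,3R\rho)$ has diameter $O(\eps^{1/4}\rho)$.}
\end{equation}

{\it Normalizing.} Choose an escaping point $a\in E$ with $|a-y|\le2\rho$. On its ray choose $b\in E$ with $|b-a|=\rho$. Let $\Lambda_\la$ be the affine map sending $h_\la(a)$ and $h_\la(b)$ to $(a-y)/\rho$ and $(b-y)/\rho$.

Write $\la=c+\sigma t$, and let $|t|,|\zeta|\le2R$. Apply (H3) to $h'$ over $W$ and to $h$ over $D(c,w)$. Use also $F(\la)=h_\la(\eta(\la))$ and Lemma \ref{lin}. We get
\begin{equation}\label{norm}
\Lambda_\la h'_\la(y+\rho\zeta)=\zeta+O(\eps^{1/2})\quad(y+\rho\zeta\in Z),\qquad
\Lambda_\la F(\la)=t+O(\eps^{1/2}).
\end{equation}
By Rouch\'e's theorem, for each $z=y+\rho\zeta\in Z$ with $|\zeta|\le3R/2$ there is a parameter $\la_z$ with
\begin{equation}\label{hit}
F(\la_z)=h'_{\la_z}(z),\qquad \la_z=c+\sigma\bigl(\zeta+O(\eps^{1/2})\bigr).
\end{equation}

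{\it Conclusion.} By (\ref{isl}), every point of $K\cap D(y,R\rho)$ is within $O(\eps^{1/4}\rho)$ of some $z\in Z\cap K$. For this $z$ we have $\la_z\in M$.

Conversely, let $|t|<R$ and $\dist(y+\rho t,K)>C\eps^{1/4}\rho$ with $C$ large. Islands are small and meet $K$, so the closed disc of radius $\eps^{1/4}\rho$ about $y+\rho t$ lies in $Z\setminus K$. By (\ref{norm}), its image under the continuous map $h'_\la$ contains $F(\la)$, where $\la=c+\sigma t$. Hence $F(\la)$ escapes and $\la\notin M$.
\end{proof}

The refined motion also lets us pass from one frame to the next.

\begin{proposition}[Matching of factors]\label{pass}
Let $(T,q,w)$ be a frame with $e^{-m(T)}\le\eps$, where $\eps$ is small. Let $\hT\subset T$ be a critical piece with $m(\hT)\ge1$, and put $\hY=f(\hT)$. Suppose that
\begin{itemize}
\item $\hY$ has hyperbolic diameter at most $\eps$ in $Y$;
\item $f^q$ maps $\hY$ univalently onto a piece $\hL$ with $\partial\hL\subset E$;
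\item $\rho:=\dist(y,\partial\hL)\le\eps|\tau|w$.
\end{itemize}
Then
\[ \delta(\hT)\asymp\frac{\rho}{|\tau|},\qquad d(\hT)\asymp\frac{\rho}{|(f^q)'(c)|},\qquad
(f^q)'(c)\,\tau(\hT)=\tau\bigl(1+O(\eps^{1/16})\bigr). \]
In particular $|\tau(\hT)|\,\delta(\hT)\asymp d(\hT)$.
\end{proposition}

\begin{proof}
Within $D(c,w)$, the map $\eta$ sends $P(\hT)$ into $\hL$ and $\partial P(\hT)$ into $\partial\hL$. So Lemma \ref{lin} gives the first estimate. The second is Koebe's theorem.

For the third, use the previous proof with $R=1$ and $\Delta\supset\hY$. By (\ref{isl}) there is $z\in Z$ with $|z-y|\asymp\eps^{1/8}\rho$. Let $\hat z\in\hY$ be its preimage under $f^q$.

We claim that $\hat z\in E(\hT)$. The pieces $f^j(\hY)$, $j<q$, miss $\hT$, as in Lemma \ref{margin}. The orbit of $z$ enters $T$ at most once. If it does, the next point lies outside $\Delta\supset\hY$, so the entry point is not in $\hT$. This proves the claim.

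Let $\hat h$ be the motion for $\hT$. Then $f_\la^q(\hat h_\la(\hat z))=h'_\la(z)$ on $D(c,\delta(\hT))$. Indeed, the two sides agree at $c$, and an iterate unramified at $z$ carries both to the motion of one point of $E$.

By (\ref{hit}),
\[ \tau(\la_z-c)=(z-y)\bigl(1+O(\eps^{3/8})\bigr),\qquad |\la_z-c|\asymp\eps^{1/8}\delta(\hT). \]
Since $f_{\la}^q$ is injective on $\hY(\la)$, we get $\la_z=\hat h_{\la_z}(\hat z)$, that is, $\eta_{\hT}(\la_z)=\hat z$. Lemma \ref{lin} now gives $\hat z-c=\tau(\hT)(\la_z-c)(1+O(\eps^{1/16}))$. Finally, $z-y=(f^q)'(c)(\hat z-c)(1+O(\eps^{1/8}))$ by Koebe's theorem. Combining the three estimates finishes the proof.
\end{proof}

\section{Long Central Cascades}

Fix a large $l$. Put $N=n_{l+1}-n_l$ and $U^j=V^{n_l-1+j}$. The return map $g=f^p:U^1\to U^0$ satisfies
\[ U^j=g^{-j}(U^0)\quad(j\le N),\qquad g(0)\in U^{N-1}\setminus U^N, \]
and $U^{N+1}=V^{n_{l+1}}$. Let $J=\lfloor\frac12\log_2l\rfloor$. By Lemma \ref{margin},
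\begin{equation}\label{mj}
m(U^j)\ge2^{1-j}\beta l\ge\beta\sqrt l\qquad(1\le j\le J+1).
\end{equation}
Call the cascade {\it short} if $N\le J$ and {\it long} otherwise. Deep inside a long cascade the margins are lost. We shall show that at those scales a definite hole in either $M$ or $K$ produces a frame.

For the rest of this section the cascade is long. We use the set $E$ and the motion $h$ of the piece $T=U^{J-1}$, and put
\[ \Omega=U^{J-5}\setminus\ov{U^{J-2}},\qquad A=U^{J-4}\setminus U^{J-3}. \]

\begin{lemma}\label{layer}
There is $\theta=\theta_l\ge e^{-m(T)}$, tending to $0$ as $l\to\infty$, such that for every $x\in A$:
\begin{enumerate}
\item $D(x,|x|/2)\subset\Omega$, and every $g$-orbit visits this disc at most once;
\item a landing domain of $T$ that meets this disc has diameter at most $\theta|x|$;
\item every point of $D(x,|x|/4)$ is within $\theta|x|$ of $E\cap K$.
\end{enumerate}
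\end{lemma}

\begin{proof}
1. The inclusion follows from (\ref{mj}) and (G1). For the same reason $|g(z)/z|\ge4$ on $\partial\Omega$. The zeros of $g$ lie in $U^N$, so this inequality holds throughout $\Omega$. An orbit moves outward through the annuli $U^j\setminus U^{j+1}$ and cannot re-enter $\Omega$. Hence it cannot visit the disc twice.

2. Such a domain $L$ lies in a landing domain $L^+\neq U^{J-2}$ of $U^{J-2}$, so $0\notin L^+$. The landing map of $L^+$ takes $L$ into a return domain. Therefore $\md(L^+,L)\ge m(U^{J-2})/2$, and (G1) applies.

3. The map $g^{J-5}:\Omega\to U^0\setminus\ov{U^3}$ is a covering of degree $2^{J-5}$. Uniformize $\Omega$ by a round annulus. The deck transformations become rotations, and they preserve $K\cap\Omega$. Being connected, $K$ meets every concentric circle. So each point $z$ is within $2\pi\,2^{5-J}$ of $K$ in the logarithmic coordinate.

If $z\in D(x,|x|/4)$, then by (G4) the inverse of this coordinate is univalent on a disc of radius $1$ about the point corresponding to $z$. It omits $0$, so Koebe's theorem gives $\dist(z,K)\le C2^{-J}|x|$. If the nearby point of $K$ lies in a landing domain, replace it by a point of $K$ on the boundary of that domain and use part 2.
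\end{proof}

\head{Parameter annuli}
Let
\[ Q^j=\{\la\in P(U^1):g_\la^i(0)\in U^1(\la)\text{ for }0\le i<j\}. \]
These are Jordan discs with $\ov{Q^{j+1}}\subset Q^j$ \cite[\S3]{L2}. We have $Q^j=P(U^j)$ for $j\le N$, and $\bigcap Q^j\subset M$.

For $k\ge5$ put $q=kp-1$ and $F(\la)=f_\la^q(\la)=g_\la^k(0)$. The map
\[ \eta_k:Q^{k+J-5}\setminus\ov{Q^{k+J-2}}\to\Omega,\qquad \eta_k(\la)=h_\la^{-1}(F(\la)), \]
is proper. Its domain lies in $Q^J=P(T')$. There $h_\la$ is $2$-quasiconformal by Lemma \ref{deep} and (H1), so $\eta_k$ is $2$-quasiregular by (H2). A proper quasiregular map between annuli is unbranched, by the Riemann--Hurwitz formula. Thus all inverse branches of $\eta_k$ on discs in $\Omega$ are $2$-quasiconformal embeddings.

Call $k\ge5$ {\it admissible} if $y=g^k(0)$ is defined and lies in $D(x,|x|/8)$ for some $x\in A$. For example, $k=N-J+4$ is admissible, with $y\in A$.

For admissible $k$ let $B=D(y,|y|/4)\subset D(x,|x|/2)$. Let $w$ be the distance from $c$ to the boundary of the component of $\eta_k^{-1}(B)$ containing $c$. Then $(T,q,w)$ is a frame, and by (G3)
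\begin{equation}\label{tw}
|\tau|w\asymp|y|.
\end{equation}
By Lemma \ref{layer}(1) the points $g^i(0)$, $i<k$, lie outside $B$. So $f^q$ has a univalent inverse branch on $B$ taking $y$ to $c$.

\head{Leaving the cascade}
Let $\hL$ be the landing domain of $T$ containing $y$. It exists because $0$ is recurrent, and $\hL\subset B$ by Lemma \ref{layer}(2). Pull it back by the inverse branch above and then by $f$. We obtain a child $S$ of $T$, with $m(S)\ge\beta\sqrt l$.

The piece $S$ is the pullback of $T$ along the first visit of $0$ to $T$ after time $(N-J+1)p$. So it does not depend on $k$. Since $f(S)\subset f(T')$, Proposition \ref{pass} applies with $\hT=S$ and $\eps=C\theta$. It gives
\begin{equation}\label{S}
|\tau|\,\delta(S)\asymp\dist(y,\partial\hL)\asymp|(f^q)'(c)|\,d(S),\qquad |\tau(S)|\,\delta(S)\asymp d(S).
\end{equation}

The depth of $U^N$ exceeds that of $T$ by $(N-J+1)p$. Also, the first return of $0$ to $U^N$ occurs no earlier than the visit that defines $S$. Hence $U^{N+1}\subset S\subset U^N$ and $\partial f(U^{N+1})\subset E(U^N)\subset E(S)$.

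The univalent map $f(S)\to T$ takes $f(U^{N+1})$ onto a landing domain of $U^N$, which lies in a return domain of $T$. The same is true for every $\la\in P(S)$. Therefore
\begin{equation}\label{exit}
\text{the pair $S\supset U^{N+1}$ satisfies the hypotheses of Lemma \ref{deep} with $\mu=m(T)/2$.}
\end{equation}

\begin{lemma}[Holes give frames]\label{hole}
Consider a sequence of long cascades with $l\to\infty$, and fix $\kappa>0$.
\begin{enumerate}
\item Suppose that $s=o(\delta(U^{J+1}))$, and that some $\la_0$ satisfies $|\la_0-c|\le s/\kappa$ and $\dist(\la_0,M)\ge\kappa s$. Then there are admissible $k$ with $s=o(w)$.
\item Suppose that $r=o(d(U^{J+1}))$, and that some $z$ satisfies $|z-c|\le r/\kappa$ and $\dist(z,K)\ge\kappa r$. Then there are admissible $k$ with $r|(f^q)'(c)|=o(|y|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We have $\la_0\in Q^j\setminus Q^{j+1}$ for some $j\ge J+1$. Put $k=j-J+4\ge5$, so that $x=\eta_k(\la_0)\in A$. Let $\varphi$ be the inverse branch of $\eta_k$ on $D(x,|x|/2)$ with $\varphi(x)=\la_0$. Let $B_1$ and $B_2$ be the discs about $x$ of radii $2\theta|x|$ and $\theta^{1/2}|x|$.

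The disc $B_1$ contains a point $e\in E\cap K$. At $\la=\varphi(e)$ we have $F(\la)=h_\la(e)\in K_\la$, so $\varphi(e)\in M$. Hence $\diam\varphi(B_1)\ge\kappa s$, while $\md(\varphi(B_2),\varphi(B_1))\to\infty$. By (G1), $\varphi(B_2)$ contains $D(c,Rs)$ with $R\to\infty$. Thus $y=\eta_k(c)\in B_2$, so $k$ is admissible, $B_2\subset B$ and $w\ge Rs$.

2. The point $f^{p-1}(z)$ lies in $U^J$ and escapes. So $x=f^q(z)\in A$ for some $k\ge5$, the orbit being a $g$-orbit from time $p-1$ on. Define $B_1$ and $B_2$ as before and pull them back along this orbit to discs $B_1^*\subset B_2^*$ containing $z$.

Each time a pullback of $B_2$ contains $0$, the $g$-orbit of $0$ visits $B_2$. So $f^q:B_2^*\to B_2$ has degree at most two, by Lemma \ref{layer}(1). Hence $\md(B_2^*,B_1^*)\to\infty$. Since $B_1^*$ meets $K$, its diameter is at least $\kappa r$. So $B_2^*\supset D(c,Rr)$ with $R\to\infty$. Then $y=g^k(0)\in B_2$, so $k$ is admissible, and the Schwarz lemma gives $Rr|(f^q)'(c)|\le|y|$.
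\end{proof}

\section{Parapuzzle Scaling and Limit Models}

Let $c$ be a Yoccoz parameter with recurrent critical point. Starting from a large $l$, list critical pieces $T_1\supset T_2\supset\cdots$ as follows. A short cascade contributes $U^1,\dots,U^N$. A long cascade contributes $U^1,\dots,U^{J+1},S$. In both cases the next entry is $U^{N+1}$, the first piece of the next cascade. Write $\delta_i$, $d_i$ and $t_i$ for $\delta(T_i)$, $d(T_i)$ and $\tau(T_i)$.

Call the step from $U^{J+1}$ to $S$ a {\it jump}, and every other step {\it ordinary}. In an ordinary step, either $T_{i+1}$ is the first child of $T_i$, or (\ref{exit}) applies. So Lemma \ref{deep} holds with $\mu\ge\beta\sqrt l/2$. Put $\eps_i=Ce^{-\mu}$. By Lemmas \ref{deep} and \ref{lin}, $\eta_{T_i}$ maps $\ov{P(T_{i+1})}$ homeomorphically onto $\ov{f(T_{i+1})}$, and on this set
\begin{equation}\label{shape}
|\la-c|\le\eps_i\delta_i,\qquad \eta_{T_i}(\la)-c=t_i(\la-c)\bigl(1+O(\eps_i^{1/2})\bigr).
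\end{equation}
Hence Proposition \ref{pass} applies to the basic frame of $T_i$, with $\eps=C\eps_i$. For ordinary steps we get
\begin{equation}\label{ratio}
t_{i+1}=t_i\bigl(1+O(\eps_i^{1/16})\bigr),\qquad \dist(c,E(T_i))\le d_{i+1}\asymp|t_i|\delta_{i+1}.
\end{equation}
Together with (\ref{S}), this gives
\begin{equation}\label{two}
|t_i|\delta_i\asymp d_i\qquad\text{for all }i\ge2.
\end{equation}

\head{Proof of Theorem A}
If $n$ is a large free level, then $V^n=T_{i+1}$ and $V^{n+1}=T_{i+2}$ for some $i$, and both are reached by ordinary steps. Part 1 is (\ref{shape}), with $\tau_n=t_i$.

By (\ref{shape}) and (\ref{ratio}), the same factor serves for $P^{n+1}$. So Lemma \ref{mod} gives
\[ \md(P^n,P^{n+1})=\md(f(V^n),f(V^{n+1}))+o(1)=2\md(V^n,V^{n+1})+o(1). \]

If the gaps $N$ are bounded, all late cascades are short and the list is a tail of the principal nest. By Lemma \ref{margin} the margins grow at least linearly, so the $\eps_i$ may be taken exponentially small. By (\ref{ratio}), $t_i$ converges exponentially fast to some $\tau\ne0$. \qed

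\head{The Fibonacci parameter}
Here all large levels are free. Lyubich \cite{L4} (see also \cite[\S3]{W}) showed that, for suitable real $b_n$, the pieces $V^n/b_n$ and their boundaries converge to $K_{-1}$ and $\partial K_{-1}$. He also showed that the rescaled return maps converge to $z^2-1$. In particular $|b_n|$ is asymptotic to the closest return $|g_{n+1}(0)|$.

Squaring maps $K_{-1}$ onto $K_{-1}+1$. So Theorem A gives $\tau(P^n-c)/b_n^2\to K_{-1}+1$, and likewise for the boundaries. By \cite[Theorem 1.3]{LM}, $|b_{n+1}/b_n|\sim a2^{-n/3}$ for some $a>0$. Formula (\ref{cap}) then gives $\md(V^n,V^{n+1})=\frac n3\ln2+\text{const}+o(1)$, and (\ref{fib}) follows.

\head{Proof of Theorem B in the recurrent Yoccoz case}
Suppose that $(M-c)/\sigma\to X$ along a sequence $\sigma\to0$, and put $s=|\sigma|$. Two consecutive steps are never both jumps, so $\delta_{i+2}/\delta_i\to0$. After passing to a subsequence we can therefore choose indices $i\to\infty$ such that $s/\delta_i\to0$ and $s/\delta_{i+1}$ is bounded below. We may assume that the steps from $T_i$ to $T_{i+1}$ are all ordinary or all jumps. In what follows $C$ may depend on the sequence.

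If the steps are ordinary, apply Proposition \ref{match} to the basic frame of $T_i$ with $\rho=C|t_i|s$. Its hypotheses hold by (\ref{ratio}), with $\eps\to0$. So $(K-c)/(t_i\sigma)\to X$, and $t_i\sigma\to0$ by (\ref{two}).

Suppose that the steps are jumps and that $X\ne\C$. Then Lemma \ref{hole}(1) provides frames with $s=o(w)$. By (\ref{S}), Proposition \ref{match} applies with $\rho=C|\tau|s$, and gives $(K-y)/(\tau\sigma)\to X$. By (\ref{tw}), $|\tau\sigma|=o(|y|)$. Koebe's theorem for the inverse branch of $f^q$ on $B$ now shows that $X$ is a limit model of $K$ at $c$.

Conversely, suppose that $(K-c)/\sigma\to X$, and put $r=|\sigma|$. Choose $i$ such that $r/d_i\to0$ and $r/d_{i+1}$ is bounded below. For ordinary steps take $\rho=Cr$. Then $\rho=o(|t_i|\delta_i)$ by (\ref{two}), and Proposition \ref{match} gives $t_i(M-c)/\sigma\to X$.

For jumps, with $X\ne\C$, use Lemma \ref{hole}(2) and take $\rho=Cr|(f^q)'(c)|$. By Koebe's theorem $(K-y)/((f^q)'(c)\sigma)\to X$. Proposition \ref{match} applies by (\ref{tw}) and (\ref{S}), and shows that $X$ is a limit model of $M$.

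It remains to consider $X=\C$. If there are only finitely many long cascades, there are no late jumps, and the arguments above did not use $X\neq\C$. If there are infinitely many, take $k=N-J+4$ and $\rho=\theta^{1/2}|y|$ in each. By Lemma \ref{layer}(3), $\dist(y,E)\le\rho$ and $(K-y)/\rho\to\C$. Koebe's theorem and Proposition \ref{match} then show that $\C$ is a limit model of both $K$ and $M$ at $c$.

In the bounded gap case all late steps are ordinary and $t_i\to\tau$. This gives the last assertion of the theorem. \qed

\head{The remaining cases of Theorem B}
If $f$ has an attracting cycle, then $c$ is interior to both sets.

If $f$ has a parabolic cycle, then $c$ is interior to $K$. In the parameter plane, $c$ is either the cusp of a hyperbolic component or the point of tangency of two components with smooth boundaries \cite{DH1}. So both sets are hairy at $c$.

If $c$ is a Yoccoz parameter with non-recurrent critical point, Rivera-Letelier \cite{RL} proved that there is $\tau\neq0$ such that $(K-c)/r$ and $\tau(M-c)/r$ have the same limits as $r\to0$. The infinitely renormalizable case is Theorem C.

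Finally, let $c$ be real. A non-repelling cycle is unique, hence symmetric, so its multiplier is real. Thus there is no irrationally indifferent cycle. Real infinitely renormalizable maps have a priori bounds \cite{LvS,LY}. So the hypotheses hold on all of $[-2,1/4]$. \qed

\section{Hairiness at Infinitely Renormalizable Parameters}

Let $g_n=f^{p_n}$ now denote renormalizations of modulus at least $m$, with $p_n\to\infty$ and nested small Julia sets $J_n\ni0$. Constants may depend on $m$.

By the Straightening Theorem with bounds \cite{DH2,McM1,McM2}, there are $\kappa$-quasiconformal maps of the plane, $\kappa=\kappa(m)$, conjugating $g_n$ to quadratic polynomials inside the equipotentials of level $1$. Compose them with the B\"ottcher maps to get $\Theta_n:\C\setminus J_n\to\{|u|>1\}$. Let $U_n\supset V_n\supset V_n'$ be the discs bounded by the curves $\ln|\Theta_n|=1,\frac12,\frac14$. Then $g_n:V_n\to U_n$ is quadratic-like and $\Theta_n\circ g_n=\Theta_n^2$. By quasisymmetry,
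\[ \diam U_n\asymp\diam J_n\asymp\dist(0,\partial V_n). \]

We have $\diam U_n\to0$. Otherwise the iterates of $f$ would be bounded on a neighborhood of $0$, which lies in the Julia set. Moreover,
\begin{equation}\label{small}
\max_{0\le j\le p_n}\diam f^j(V_n')\to0.
\end{equation}
Indeed, $f^{p_n-j}:f^j(V_n)\to U_n$ is univalent for $1\le j\le p_n$. If (\ref{small}) failed, Koebe's theorem would give discs of fixed radius, centered on the Julia set, that are mapped into $U_n$ by iterates of $f$. This is impossible since $\diam U_n\to0$.

\begin{lemma}\label{dyn}
After passing to a subsequence, there is $\vartheta<1$ such that
\[ \dist(z,K)\le C\vartheta^n\dist(z,J_n)\qquad(z\in U_n). \]
\end{lemma}

\begin{proof}
Let $\rho_n$ and $\rho_K$ be the hyperbolic densities of $\widehat\C\setminus J_n$ and $\widehat\C\setminus K$. Fix $k$ and let $n$ be large. By (\ref{small}), $g_n$ is an iterate of the quadratic-like map $g_k$ on $V_n'$. So a point $z\in V_n'$ lies in $J_k$ if and only if $g_n(z)$ does.

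The connected set $J_k$ contains $J_n$ and is not contained in $\ov{U_n}$. So $\Theta_n(J_k\setminus J_n)$ meets every circle $\ln|u|=t$ with $0<t\le1$. Its intersection with that circle is invariant under rotation by $2\pi/2^j$ whenever $2^jt<1/2$. Since $\Theta_n$ is $\kappa$-quasiconformal, every point of $U_n\setminus J_n$ is within bounded $\rho_n$-distance of $J_k\setminus J_n$. By the Schwarz lemma, $\rho_n\le\vartheta\rho_k$ on $U_n\setminus J_k$, with $\vartheta=\vartheta(m)<1$.

Pass to a subsequence so that this holds for consecutive indices and the $U_n$ are nested. Then $\rho_n\le\vartheta^{n-1}\rho_K$ on $U_n\setminus K$. Finally, $\rho_K(z)\le2/\dist(z,K)$, and $\rho_n(z)\ge1/(C\dist(z,J_n))$ on $U_n$ by Koebe's theorem.
\end{proof}

\head{Proof of Theorem C}
Since $0\in J_n$, Lemma \ref{dyn} shows that $K$ is hairy at $0$. Hence it is hairy at $c=f(0)$. For $M$ we may assume that $c\in\partial M$.

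Fix $n$ and drop it from the notation for $g$, $U$, $V$ and $\Theta$. Repelling periodic points are dense in $K$. So by Lemma \ref{dyn} we can choose finitely many of them, $e_1,e_2,\dots$, in $U\setminus\ov V$, whose $\Theta$-images are $\theta_n$-dense in $\{\frac12\le\ln|u|\le1\}$. Here distances are hyperbolic distances in $\{1<|u|<\infty\}$, and $\theta_n\to0$ as $n\to\infty$.

Over a small disc $O\ni c$, the maps $g_\la=f_\la^{p_n}:V(\la)\to U$ are quadratic-like. Their boundary curves move holomorphically and equivariantly, and the $e_i$ move as periodic points. Extend this motion to a motion $h_\la$ of the plane. Shrink $O$ so that $h_\la$ is $2$-quasiconformal. Let $M_g\subset M$ be the set of $\la\in O$ for which $g_\la$ has connected Julia set.

Straighten $g_\la$ using $\Theta\circ h_\la^{-1}$ on the fundamental annulus. We use the following properties of the resulting map $\chi:O\to\C$ (see \cite{DH2}, \cite[\S3.2]{L2} and \cite{Ha}).
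\begin{itemize}
\item It is continuous, and $\chi^{-1}(M)=M_g$.
\item It is holomorphic on the interior of $M_g$. It is injective on $M_g$, which for small $O$ is part of a small copy of $M$.
\item Off $M_g$, the map $\xi=\Phi_M\circ\chi$ is $2\kappa$-quasiregular. If $g_\la^k(0)$ lies in the fundamental annulus, then $\xi(\la)^{2^{k-1}}=\Theta(h_\la^{-1}(g_\la^k(0)))$.
\end{itemize}

In particular $\chi(c)\in\partial M$, and $\chi$ has a well-defined local degree at $c$. The degree is positive, because $c$ is a limit of parameters outside $M_g$, where $\chi$ is quasiregular. It is at most one, because $\chi(c)$ is a limit of centers of hyperbolic components, and each center has at most one preimage, which is simple. So every point of $\C\setminus M$ close to $\chi(c)$ has exactly one preimage close to $c$.

Now let $\la\notin M$ be close to $c$, and let $B$ be the hyperbolic disc of radius $1$ about $u=\xi(\la)$. By Koebe's theorem, $\Phi_M^{-1}(B)$ has diameter $O(\dist(\chi(\la),M))$, so it is close to $\chi(c)$. Hence $\xi$ has a $2\kappa$-quasiconformal inverse on $B$, and the image omits $c$.

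Squaring is a local isometry. So within distance $\theta_n$ of $u$ there is a point $u'$ that is mapped to some $\Theta(e_i)$ by repeated squaring. For the parameter $\xi^{-1}(u')$ the critical orbit lands on a periodic point, so this parameter lies in $M$. By (G1) and (G2),
\[ \dist(\la,M)\le C\theta_n^{1/(2\kappa)}\,|\la-c| \]
for all $\la$ close enough to $c$. Since $n$ was arbitrary, $M$ is hairy at $c$. \qed

\appendix
\section{Distortion of sets in the plane}

The following estimates are classical; see \cite[Chapter 2]{McM1} and \cite{LV}.
\begin{itemize}
\item[(G1)] If $B\subset A$ are topological discs with $\md(A,B)=\mu\ge1$, then $B$ has hyperbolic diameter $O(e^{-\mu})$ in $A$, and $\diam B\le Ce^{-\mu}\dist(B,\partial A)$. A set of hyperbolic diameter $\eps\le1$ in $A$ has Euclidean diameter $O(\eps)\dist(x,\partial A)$, for any of its points $x$.
\item[(G2)] A $\kappa$-quasiconformal map changes moduli by a factor of at most $\kappa$. Pulling back by a proper holomorphic map of degree at most two between discs divides the modulus of a subdisc by at most $2$. It takes a connected set of hyperbolic diameter $\eps\le1$ to components of hyperbolic diameter $O(\eps^{1/2})$.
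\item[(G3)] Let $\eta$ be a $2$-quasiconformal homeomorphism of a plane domain $W$ onto $D(y,R)$, with $\eta(c)=y$. Then $|\eta(\la)-y|\asymp R$ for $|\la-c|=t_0\dist(c,\partial W)$.
\item[(G4)] Suppose that a point of an annulus is separated from each boundary component by a subannulus of sufficiently large modulus. Then in the logarithmic uniformizing coordinate its distance to the boundary is at least $1$.
\end{itemize}

Let $r(A)$ be the conformal radius of a disc $A$ at $0$, and let $\operatorname{cap}B$ be the logarithmic capacity of $\ov B$. If $0\in B\subset A$ and $\diam B=o(\dist(0,\partial A))$, then
\begin{equation}\label{cap}
\md(A,B)=\ln\frac{r(A)}{\operatorname{cap}B}+o(1).
\end{equation}
Indeed, the Riemann map of $A$ is asymptotically linear on a large neighborhood of $B$, which reduces the formula to the case of a round disc $A$.

\begin{lemma}\label{mod}
Let $0\in B_n\subset A_n$ be Jordan discs with $\diam B_n=o(\dist(0,\partial A_n))$. Let $A_n'$ and $B_n'$ be their images under homeomorphisms of the closures, possibly different, of the form $z\mapsto z(1+o(1))$ uniformly. Then $\md(A_n',B_n')-\md(A_n,B_n)\to0$.
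\end{lemma}

\begin{proof}
Rescale so that $\dist(0,\partial A_n)=1$. Along subsequences, $A_n$ and $A_n'$ have the same Carath\'eodory limit, so $r(A_n')/r(A_n)\to1$.

Now rescale so that $\diam B_n=1$. Along subsequences, $\ov{B_n}$ and $\ov{B_n'}$ have the same Hausdorff limit. Capacity is continuous on continua, so $\operatorname{cap}B_n'/\operatorname{cap}B_n\to1$. Apply (\ref{cap}).
\end{proof}

\end{document}
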